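\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Oc}{\mathbb O}
\newcommand{\T}{\mathbb T}
\newcommand{\s}[1]{{\mathbb S}^{#1}}
\newcommand{\ed}{{\rm d}}
\newcommand{\w}{\wedge}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ol}{\overline}
\newcommand{\mcl}{\mathcal L}
\newcommand{\mcc}{\mathcal C}
\newcommand{\mca}{\mathcal A}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\begin{document}
\title{Desingularizations of a Multiple Cayley Plane:\\ Arbitrary Topology at Bounded Volume}
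\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Cayley plane of multiplicity $Q$ in the octonions $\Oc$ is the $2$-ruled cone associated to a $Q$-fold cover of a line in a twistor fiber. Every compact connected oriented smooth $4$-manifold with nonempty connected boundary is shown to be an embedded Cayley desingularization, in the unit ball, of the plane of multiplicity four. The proof deforms branched solutions of the Fueter equation, after removing their double points with exponentially growing solutions. Similarly, every closed connected oriented $3$-manifold, with three balls removed, is an embedded associative desingularization of a triple plane in $\R^7$.
\end{abstract}

\tableofcontents

\section{Introduction}

We show that a single Cayley cone has smooth desingularizations of arbitrary topology. Let $P\subset\Oc$ be a Cayley plane, and let $W$ be any compact connected oriented smooth $4$-manifold with nonempty connected boundary. By Theorem \ref{thm:main}, the unit ball of $\Oc$ contains embedded Cayley $4$-folds diffeomorphic to $W$, with boundary in $\s7$, that converge to $P$ with multiplicity four. Thus all such manifolds occur among smooth volume minimizers that are arbitrarily close to a flat disc and have about four times its volume. If $\partial W$ has $k$ components, multiplicity $4k$ suffices. Theorem \ref{thm:assoc} is the analogue for associative $3$-folds, with multiplicity three.

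Fox \cite{fox} used branched covers of Riemann surfaces to construct $2$-ruled Cayley cones with complicated links. Extending work of Lotay \cite{lotay}, he deformed many of them into non-conical Cayley $4$-folds, all of which are parametrized by plane bundles over surfaces. The gluing theory of Englebert \cite{eng} takes a smooth model of the cone as its input. Complex surfaces such as $zw=f(x)$ already have unbounded Betti numbers at bounded volume, but they meet a ball in Stein domains, whose topology is severely restricted. Constructions of complicated minimizers such as \cite{ddh} alter the ambient metric. Here the metric is flat.

The construction starts from a presentation of $W$ as a branched cover of the $4$-ball, due to Piergallini and Zuddas \cite{pz}. Near $P$ the Cayley equations linearize to the Fueter equation, and there are two difficulties. The first is to deform a branched solution of the linear equation into a Cayley $4$-fold. The closest earlier result is He's construction of immersed special Lagrangians from nondegenerate $\mathbb Z/2$ harmonic $1$-forms \cite{he}. The deformation theory of such forms and spinors is due to Takahashi, Donaldson and Parker \cite{tak,don,parker}, and forms on $\R^n$ with prescribed branch sets are constructed by Chen, He and Salm \cite{chs}. We write the solution as a graph over its vertical tangent plane. As with the partial Legendre transforms of \cite{kps,lpz}, this gives a degenerate equation for smooth unknowns, and we solve it by the continuity method.

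The second difficulty is that $4$-folds in $\Oc$ have stable double points. We remove them by an Oka principle for the Fueter equation. It combines exponential solutions in the style of \cite{su} with the shears and sprays of complex analysis \cite{rr,gromov}.

The desingularizations are local, like Milnor fibers. We do not show that they extend to complete asymptotically conical $4$-folds, and we do not determine which $3$-manifolds are links of Cayley cones.

\section{Multiple Cayley planes}\label{sec:planes}

Identify $\Oc$ with $\C^4$, with coordinates $(x,z,w,s)$. Put $\om_x=\frac i2\ed x\w\ed\bar x$, and similarly for the other coordinates. For $\la\ge0$ let
\[
\om^\la=\om_x+\om_z+\la(\om_w+\om_s),\qquad \Omega=\ed x\w\ed z\w\ed w\w\ed s .
\]
The Cayley form is $\Phi=\frac12\om^1\w\om^1+\Re\Omega$, and $P=\{w=s=0\}$ is a Cayley plane. Coordinates obtained from these by an element of $\Spin(7)$ preserving $P$ are called \emph{adapted}. Such elements induce every rotation of $P$ \cite{hl}.

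Under the correspondence of \cite{fox}, $P$ comes from a line in a fiber of the twistor fibration $\mathcal J:{\rm G}(2,\Oc)\to\s6$. A degree $Q$ cover of this line gives $QP$, the plane with multiplicity $Q$. Let $B^8\subset\Oc$ and $B^4\subset P$ be the closed unit balls.

\begin{defn}
A compact $4$-manifold $W$ \emph{desingularizes} $QP$ if there are smooth embedded Cayley $4$-folds $M_n\subset B^8$, diffeomorphic to $W$ and meeting $\s7$ transversely along $\partial M_n=M_n\cap\s7$, that converge to $Q[B^4]$ as currents and to $B^4$ in Hausdorff distance.
\end{defn}

The $M_n$ are calibrated, so they minimize volume and their volumes tend to $Q\operatorname{vol}(B^4)$.

Let $\psi^\la$ be the $4$-form with values in $\C^3\oplus\R=\R^7$ whose components are
\begin{equation}\label{eq:psi}
\begin{aligned}
\psi_1&=\om^\la\w(\ed z\w\ed w-\ed\bar x\w\ed\bar s),&
\psi_2&=\om^\la\w(\ed z\w\ed s+\ed\bar x\w\ed\bar w),\\
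\psi_3&=\om^1\w(\ed w\w\ed s-\ed\bar x\w\ed\bar z),&
\psi_4&=\Im\Omega .
\end{aligned}
\end{equation}
A $4$-fold is Cayley, for one of its orientations, exactly when $\psi^1$ vanishes on it (Appendix \ref{app:algebra}). Hence for $\la>0$ an immersion $F=(\pi,u)$ into $P\oplus P^\perp$ satisfies $F^*\psi^\la=0$ exactly when $(\pi,\sqrt\la\,u)$ is Cayley. For every $\la\geq0$ the system is the same in all adapted coordinates.

We will use two kinds of graph. Below, $*$ denotes a real multilinear expression with constant coefficients, and $\bar s_x$ means $\partial_x(\bar s)$. On the graph of $u=(w,s)$ over $P$, the pair $(\psi_1,\psi_2)$ is a constant multiple of
\begin{equation}\label{eq:fueter}
Du+\la\,\nabla u*\nabla u*\nabla u,\qquad Du=(w_{\bar z}+\bar s_x,\ s_{\bar z}-\bar w_x),
\end{equation}
times the volume form. Here $D$ is the Fueter operator. On the graph of $(z,s)$ over the $(x,w)$-plane, put
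\[
J=|z_w|^2-|z_{\bar w}|^2,\qquad \mu=(|\nabla z|+|\nabla_ws|)(1+|\nabla_xs|),
\]
and let $\Theta$ stand for any expression $\nabla_wz*\nabla_xs+\nabla_xz*\nabla_ws$. Expanding \eqref{eq:psi} shows that $\psi_1$ and $\bar\psi_3$ are constant multiples of
\begin{equation}\label{eq:vertical}
\begin{split}
H_1&=z_{\bar w}-(J+\la)\bar s_x+\nabla_wz*\nabla_xz*\nabla_ws+\la\,\Theta*\nabla_xs,\\
H_2&=\bar s_w+z_{\bar x}+\Theta*(\nabla_xz,\nabla_ws),
\end{split}
\end{equation}
times $\om_x\w\om_w$. Throughout, $C_0$ denotes an absolute constant and $\mu_0>0$ is a sufficiently small absolute constant.

\begin{lem}\label{lem:graphs}
Suppose that $\la\ge0$ is small in terms of a bound for the gradient of the graph.
\begin{itemize}
\item On a graph over $P$, the system $\psi^\la=0$ is equivalent to $\psi_1=\psi_2=0$.
\item On a graph over the $(x,w)$-plane with $\mu<\mu_0$, it is equivalent to $H_1=H_2=0$.
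\end{itemize}
In each case the four real equations have independent differentials as functions of the gradient.
\end{lem}

\begin{proof}
For independence, differentiate with respect to $(w_{\bar z},s_{\bar z})$ in the first case and $(z_{\bar w},s_{\bar w})$ in the second. Both base planes are Cayley, and the chosen equations are the ones that are odd under reflection in the base plane. By \cite[\S IV.2]{hl}, these four equations imply the other three if the Jacobian determinant of the graphing function has absolute value less than one. After rescaling $P^\perp$ by $\sqrt\la$, this determinant is $O(\la^2)$ in the first case and at most $C_0\mu^2$ in absolute value in the second. This proves the lemma for $\la>0$. By the implicit function theorem, a gradient solving the four equations for $\la=0$ is a limit of gradients solving them for $\la>0$.
\end{proof}

\section{Branched solutions of the Fueter equation}\label{sec:branched}

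It is convenient to work on closed manifolds. Let $\T$ be the quotient of $P$ by a lattice and let $X$ be a closed connected oriented $4$-manifold. For a map $F=(\pi,u):X\to\T\times P^\perp$, let $R$ denote the critical set of $\pi$. On $X\setminus R$ we pull back $D$ by $\pi$. There $F^*\psi^0=0$ is the linear equation $Du=0$.

\begin{defn}
An immersion $F$ is \emph{well ramified} if $F^*\psi^0=0$ near $R$ and the following holds at each $y\in R$. In some adapted coordinates, $F$ parametrizes a graph over the $(x,w)$-plane near $y$, and at $y$ we have $\mu<\mu_0$ and the real $2\times2$ matrix $\nabla_w(z_w)$ is invertible.
\end{defn}

In such a graph, $H_1=0$ gives $|z_{\bar w}|\le\frac12|z_w|$. The Jacobian of $\pi$ is $J$, so $R=\{z_w=0\}$. Thus $R$ is a closed surface and $X\setminus R$ is connected.

\begin{lem}\label{lem:local}
Suppose that the critical set of $\pi:X\to\T$ is a closed surface $R$, that $\sigma=\pi|_R$ is a real analytic immersion, and that near $R$ there are coordinates $(t,\zeta)\in\R^2\times\C$ in which
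\begin{equation}\label{eq:normal}
\pi(t,\zeta)=\sigma(t)+\Re(\zeta^2)\,n_1(t)+\Im(\zeta^2)\,n_2(t)
\end{equation}
for local analytic orthonormal normal frames $n_1,n_2$. Then every analytic $b_0:R\to P^\perp$ has a smooth extension $u$ to $X$ for which $(\pi,u)$ is well ramified.
\end{lem}

\begin{proof}
Two choices of $\zeta$ differ by a rotation or reflection depending on $t$, so $\zeta$ is the fiber coordinate of an analytic plane bundle over $R$. Locally choose an analytic family of adapted coordinates whose $z$-axis $E_t$ has basis $n_1(t),n_2(t)$. The complex structure of these coordinates is $\mathcal J(E_t)$. It depends only on the oriented plane $E_t$ and changes sign with the orientation. The complex linear maps $\zeta\mapsto b_1\zeta\in P^\perp$ therefore form a well defined real vector bundle of rank four over $R$. Choose a nowhere vanishing analytic section $b_1$.

Express $u$ in the moving coordinates. In \eqref{eq:fueter} we have $\partial_{\bar z}=(2\bar\zeta)^{-1}\partial_{\bar\zeta}$. The derivatives along the $x$-axis are analytic combinations of the $\partial_{t_j}$ and the rotation field $i\zeta\partial_\zeta-i\bar\zeta\partial_{\bar\zeta}$. So $Du=0$ takes the form
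\begin{equation}\label{eq:goursat}
u_{\bar\zeta}=\bar\zeta\,\mathcal Pu,
\end{equation}
where $\mathcal P$ is a real linear first order operator in these fields with analytic coefficients. By Appendix \ref{app:goursat} there is a unique formal solution whose terms free of $\bar\zeta$ are $b_0+b_1\zeta$, and it converges. By uniqueness the local solutions agree near $R$. Extend $u$ to $X$ with a cutoff.

At a point of $R$, rotate $P^\perp$ by ${\rm SU}(2)$ so that $b_1=(c,0)$ with $c>0$. Then $(\pi,u)$ is locally a graph over the $(x,w)$-plane, and at the point $\nabla z=0$, $\nabla_ws=0$, $z_{ww}=2/c^2$ and $z_{w\bar w}=0$.
\end{proof}

Away from $R$ we will solve the equation approximately, at the cost of an error in a fixed open set $X_0\subset X$. The following is the usual duality proof of Runge's theorem \cite{mal}.

\begin{lem}\label{lem:runge}
Let $Y\subset X\setminus R$ be an open set, every component of which meets $X_0$, and let $f\in C_c^\infty(Y,\C^2)$. Then there are $v_n\in C^\infty_c(Y,P^\perp)$ and $g_n\in C_c^\infty(Y\cap X_0,\C^2)$ such that $f+Dv_n-g_n\to0$ in $C^\infty(X)$.
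\end{lem}

\begin{proof}
A distribution $\phi$ that annihilates all $Dv$ and all $g$ satisfies $D^*\phi=0$ on $Y$ and vanishes on $Y\cap X_0$. It is harmonic for the flat metric, so it vanishes on $Y$ and annihilates $f$. Apply the Hahn--Banach theorem.
\end{proof}

\section{Estimates along the ramification surface}\label{sec:estimates}

Fix a well ramified $F$ and an open neighborhood $U$ of $R$ such that $F^*\psi^0=0$ near $\ol U$. We first reduce the Cayley system to four equations in four unknowns.

Choose a complement $\mathcal N\subset X\times\Oc$ to $\ed F(TX)$ that equals $P^\perp$ outside a compact subset of $U$. The unknown will be a section $V$ of $\mathcal N$. By Lemma \ref{lem:graphs}, for $y\in\ol U$ the derivative of $\ell\mapsto\ell^*\psi^0$ at the linear map $\ell=\ed F_y$ has a four dimensional image in $\R^7$. Choose a rank three subbundle $\mathcal K\subset X\times\R^7$ that is complementary to this image over $\ol U$ and equals $\{\psi_1=\psi_2=0\}$ outside a compact subset of $U$. Both choices are possible because complements to a subspace form an affine space. After dividing by a fixed volume form, define
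\[
G_\la(F+V)=(F+V)^*\psi^\la\mod\mathcal K .
\]
Outside $U$ we identify $G_\la$ with the expression \eqref{eq:fueter}.

If $\la$ and $\|V\|_{C^1}$ are small, then $G_\la(F+V)$ vanishes at a point exactly when $(F+V)^*\psi^\la$ does. Outside $U$ this is Lemma \ref{lem:graphs}. Over $\ol U$, both conditions define submanifolds of codimension four in the space of triples $(y,\la,\ell)$ near $(y,0,\ed F_y)$, and one contains the other.

Cover $R$ by finitely many graphs over boxes $\{|x-x_0|<r_1,\ |w-w_0|<r_2\}$ lying in $U$, such that the boxes of half the size still cover $R$. Taking $r_1\ll r_2\ll1$, we arrange that
\begin{equation}\label{eq:box}
\mu<\mu_0,\qquad w\mapsto z_w \text{ is uniformly bi-Lipschitz},\qquad |z_w|\ge c>0\text{ if }|w-w_0|\ge r_2/4 .
\end{equation}
These conditions persist for $F+V$ when $V$ is small in $C^2$.

Write $(p,q)$ for a variation of $(z,\bar s)$. On $R$, with $\la=0$, the linearization of \eqref{eq:vertical} is triangular. Its diagonal entries are $p_{\bar w}+O(\mu)\nabla_wp$ and $q_w+O(\mu)\nabla_wq$, so its symbol is invertible on the conormal vector $\ed\Re z_w$. Using local sections divisible by $\Re z_w$ and a partition of unity, we can therefore choose $V_1$, vanishing on $R$, such that
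\[
G_\la(F+\la V_1)=\la\kappa_\la\ \text{ on }\ol U,\qquad \kappa_0=0\ \text{ on }R,
\]
where $\kappa_\la$ is smooth in $\la$. By choosing the boxes smaller, we can make $\kappa_\la$ as small on them as we wish for small $\la$.

\begin{defn}
A pair $(\la,V)$ is \emph{admissible} if $0\le\la\le\la_1$, the section $V$ is smooth with $\|V\|_{C^{10}}\le\delta_1$, and $G_\la(F+V)=\tau\la\kappa_\la$ on $U$ for some $\tau\in[0,1]$. The derivative of $V\mapsto G_\la(F+V)$ is denoted by $L_{\la,V}$.
\end{defn}

\begin{prop}\label{prop:estimates}
If $\la_1$ and $\delta_1$ are small, the following hold for any family of admissible pairs.
\begin{itemize}
\item If $G_\la(F+V)$ is bounded in $C^\infty(X)$, then so is $V$.
\item If $V$ is bounded in $C^\infty(X)$, and $L$ is $L_{\la,V}$ or its formal adjoint, then for all smooth $\phi$
\begin{equation}\label{eq:global}
\|\phi\|_{H^k}\le C_k\big(\|L\phi\|_{H^{k+1}}+\|\phi\|_{L^2}\big),
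\end{equation}
with $C_k$ uniform in the family. For $\la>0$ the operator $L$ is elliptic.
\end{itemize}
\end{prop}

Outside the half boxes the equation is uniformly elliptic and these are standard interior estimates. The rest of this section proves them in a box.

The graphing function of $F+V$ and the section $V$ determine each other by the implicit function theorem, with corresponding bounds on derivatives. Both $H=(H_1,H_2)$ and $G_\la$ are smooth functions of $\la$ and the $1$-jet of the graph. They cut out the same submanifold transversely, so $H=MG_\la$ for a smooth invertible matrix $M$. An admissible pair thus gives a solution of
\begin{equation}\label{eq:chart}
H-\tau\la M\kappa_\la=0 .
\end{equation}
The linearization $\mcl$ of \eqref{eq:chart} at this solution agrees with $L_{\la,V}$ up to bundle isomorphisms and a change of coordinates.

The first component of \eqref{eq:chart} gives $|z_{\bar w}|\le C_0\mu|\nabla_wz|+C\la$. Hence we may write $J+\la=\rho^2$, where
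\begin{equation}\label{eq:rho}
C_0^{-1}\rho^2\le|\nabla_wz|^2+\la\le C_0\rho^2,\qquad 0\le\rho\le1,\qquad|\nabla(\rho^2)|\le C\rho .
\end{equation}
In particular $\rho$ is uniformly Lipschitz. Differentiating \eqref{eq:vertical} in the direction $\eta=(p,q)$ gives
\begin{equation}\label{eq:L}
\begin{split}
\mcl_1\eta&=p_{\bar w}-\rho^2q_x+a_1\nabla_wp+a_2(\nabla_xp,\nabla_wq)+\la a_3\nabla_xq+\la a_6\eta,\\
\mcl_2\eta&=q_w+p_{\bar x}+a_4(\nabla p,\nabla_wq)+a_5\nabla_xq+\la a_7\eta .
\end{split}
\end{equation}
The $a_j$ are real linear maps depending smoothly on the $1$-jet of the graph, and
\begin{equation}\label{eq:small}
|a_1|+|a_3|+|a_4|\le C_0\mu_0,\qquad |a_2|+|a_5|\le C_0\mu_0\,\rho .
\end{equation}
The second term of \eqref{eq:chart} contributes $O(\la|\kappa_\la|)$ to the first order coefficients. This is why $\kappa_\la$ was made small.

The adjoint has the same form. Indeed, $H$ is a constant linear combination of minors of $\nabla(z,s)$. By the Piola identity its linearization $\sum a^j\partial_j$ satisfies $\sum\partial_ja^j=0$, so the terms of order zero in $\mcl^*$ again carry a factor $\la$. Now transpose \eqref{eq:L}, interchange the two unknowns and the two equations, and replace $x$ by $\bar x$. This puts $-\mcl^*$ in the form \eqref{eq:L}, \eqref{eq:small}. So it suffices to treat $\mcl$.

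Let $\|\cdot\|$ be the $L^2$ norm, and put
\[
E(\eta)^2=\|\nabla p\|^2+\|\nabla_wq\|^2+\|\rho\nabla_xq\|^2 .
\]

\begin{lem}\label{lem:basic}
If $\eta$ has compact support in the box and $\mcl\eta=(\rho f+g,\,h)$, then
\begin{equation}\label{eq:basic}
E(\eta)^2\le C\big(\|f\|^2+\|g\|^2+\|h\|^2+\|\eta\|^2+\|\nabla g\|\,\|q\|\big).
\end{equation}
Moreover, for every $\theta>0$,
\begin{equation}\label{eq:poincare}
\|q\|\le\theta\|\nabla_wq\|+C_\theta\|\rho q\| .
\end{equation}
The constants are the same for all admissible pairs.
\end{lem}

\begin{proof}
Integrating by parts twice gives $\int p_{\bar w}\ol{q_x}=\int p_{\bar x}\ol{q_w}$. Therefore
\[
I:=\|q_w\|^2+\|\rho q_x\|^2=\Re\int\Big((q_w+p_{\bar x})\ol{q_w}-(p_{\bar w}-\rho^2q_x)\ol{q_x}\Big).
\]
Substitute \eqref{eq:L}. In only two of the resulting terms does $\nabla_xq$ appear without a factor $\rho$. The first is $\int g\,\ol{q_x}$, which is bounded by $\|\nabla g\|\,\|q\|$. The second is $\int(a_1\nabla_wp)\ol{q_x}$. Two integrations by parts exchange its derivatives, and bound it by
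\[
C_0\mu_0\|\nabla_xp\|\,\|\nabla_wq\|+C\|\nabla p\|\,\|q\| .
\]
With \eqref{eq:rho} and \eqref{eq:small} this gives
\[
I\le C_0\mu_0E^2+CE(\|f\|+\|h\|+\|\eta\|)+\|\nabla g\|\,\|q\| .
\]

For a compactly supported function of one complex variable, either complex derivative controls the gradient in $L^2$. Apply this to $q$ in the variable $w$, to $\rho q$ in the variable $x$, and to $p$ in both. Reading off $p_{\bar w}$ and $p_{\bar x}$ from \eqref{eq:L}, we obtain
\[
E\le C_0\sqrt I+C_0\mu_0E+C(\|f\|+\|g\|+\|h\|+\|\eta\|).
\]
For small $\mu_0$ the two inequalities imply \eqref{eq:basic}.

By \eqref{eq:box}, the set $\{\rho<\epsilon\}$ has area $O(\epsilon^2)$ in each $w$-disc. The H\"older and Sobolev inequalities on these discs bound the $L^2$ norm of $q$ on this set by $C\sqrt\epsilon\,\|\nabla_wq\|$. On its complement $|q|\le\rho|q|/\epsilon$. This proves \eqref{eq:poincare}.
\end{proof}

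\begin{proof}[Proof of Proposition \ref{prop:estimates}]
If $\la>0$ then $\rho>0$, and \eqref{eq:basic} with $g=0$ gives $\|\eta\|_{H^1}\le C_\la(\|\mcl\eta\|+\|\eta\|)$. This forces $\mcl$ to be elliptic.

Next we prove \eqref{eq:global}. Put $[\eta]_{-1}=\|\eta\|$ and
\[
[\eta]_k=\|\eta\|_{H^k}+\|\nabla^k(\nabla p,\nabla_wq)\|+\|\rho\nabla^{k+1}q\|\qquad(k\ge0).
\]
Take two nested concentric boxes containing the half box. It suffices to bound $[\eta]_k$ on the smaller box by a multiple of
\[
\mathsf B=[\eta]_{k-1}+\|\mcl\eta\|_{H^{k+1}},
\]
computed on the larger one. Choose a cutoff $\chi=\chi_1(x)\chi_2(w)$ between the two. By \eqref{eq:box} we have $|\nabla_w\chi|\le C\rho$. Set
\[
\mathsf S=\sum_{|\alpha|=k}E(\chi\partial^\alpha\eta),\qquad \mathsf T=\|\chi\nabla^kq\| .
\]
Then $\|\chi\nabla^k(\nabla p,\nabla_wq)\|\le C(\mathsf S+\mathsf B)$. Two commutators appear in $\mcl(\chi\partial^\alpha\eta)$.
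\begin{itemize}
\item By \eqref{eq:L} and the bound on $\nabla_w\chi$, we have $[\mcl,\chi]\partial^\alpha\eta=(\rho f,h)$ with
\[
|f|+|h|\le C(|\nabla^kp|+\rho|\nabla^kq|).
\]
\item The commutator $[\mcl,\partial^\alpha]\eta$ contains derivatives of order at most $k$. In its first component, the coefficient of $\nabla^{k-1}\nabla_xq$ is $O(\rho)$ by \eqref{eq:rho}. The other terms of that component are combinations, with smooth bounded coefficients, of $\nabla^{k-1}(\nabla p,\nabla_wq)$ and of derivatives of $\eta$ of order less than $k$. Call their sum $g_\alpha$.
\end{itemize}
Thus $\mcl(\chi\partial^\alpha\eta)=(\rho f+g,h)$, where $g=\chi(g_\alpha+\partial^\alpha\mcl_1\eta)$ and
\[
\|f\|+\|g\|+\|h\|\le C(\mathsf T+\mathsf B),\qquad\|\nabla g\|\le C(\mathsf S+\mathsf T+\mathsf B).
\]
Now \eqref{eq:basic} gives $\mathsf S\le C(\mathsf T+\mathsf B)$, while \eqref{eq:poincare} gives $\mathsf T\le\theta\mathsf S+C_\theta\mathsf B$. For small $\theta$ we conclude that $\mathsf S+\mathsf T\le C\mathsf B$, as required.

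For the first statement, apply the same argument to the solution $\eta=(z,\bar s)$ itself. Admissibility bounds $[\eta]_9$. Suppose that $k\ge10$ and that $[\eta]_{k-1}$ is bounded, so that $\eta$ is bounded in $C^{k-4}$. Applying $\partial^\alpha$ to \eqref{eq:chart} gives an expression for $\mcl\partial^\alpha\eta$. Its terms of order $k$ are linear in $\nabla^k\eta$ and have the form described in the second item above, apart from terms $\la\,O(|\nabla^k\eta|)$, which can be included in $(\rho f,h)$.

The remaining terms are products of derivatives of order less than $k$. After one more differentiation they are bounded multiples of products $\prod\nabla^{j_i}\eta$ with $2\le j_i\le k$ and $\sum(j_i-1)\le k+1$. Since $k\ge10$, at most one $j_i$ exceeds $k-4$. So these terms, multiplied by $\chi$, are bounded in $H^1$ by $C(\mathsf T+1)$ and can be included in $(g,h)$. The argument above, with $\mathsf B$ replaced by a constant, bounds $[\eta]_k$ on a smaller box. Induction on $k$ completes the proof.
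\end{proof}

\section{Deforming a branched solution}\label{sec:deform}

The next proposition has two uses. With $\la=0$ it corrects an approximate solution of the Fueter equation, moving the ramification surface slightly. With $\la>0$ it produces Cayley $4$-folds. We keep the notation of Section \ref{sec:estimates}, and let $X_0$ be a nonempty open set disjoint from $\ol U$.

\begin{prop}\label{prop:deform}
Let $e_n\to0$ in $C^\infty(X)$, with $e_n=0$ on $U$. For all large $n$ and all small $\la\ge0$ there are a smooth section $V$ of $\mathcal N$ and a smooth $\xi$ supported in $X_0$ such that
\[
G_\la(F+V)=G_0(F)-e_n+\xi .
\]
For some fixed $k$ and every $j$,
\begin{equation}\label{eq:size}
\|V\|_{C^j}\le C_j(\la+\|e_n\|_{H^k})^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Write $L_0=L_{0,0}$. By \eqref{eq:global}, the smooth kernels of $L_0$ and $L_0^*$ are finite dimensional. On the connected set $X\setminus R$ the operator $L_0$ is $D$, up to bundle isomorphisms. So no nonzero element of $\ker L_0^*$ vanishes on $X_0$. Choose a finite dimensional space $\Xi$ of smooth sections supported in $X_0$ such that no nonzero element of $\ker L_0^*$ is orthogonal to $\Xi$.

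Let $\pr$ be the $L^2$ projection onto the finite dimensional space $K$ of smooth pairs $(V,\xi)$ with $L_0V=\xi\in\Xi$. Define
\[
\mca_{\la,V}(\dot V,\xi)=\big(L_{\la,V}\dot V-\xi,\ \pr(\dot V,\xi)\big).
\]
Then $\mca_{0,0}$ is injective on smooth pairs, and for some $k$
\begin{equation}\label{eq:inj}
\|\dot V\|+\|\xi\|\le C\|\mca_{0,0}(\dot V,\xi)\|_{H^k}.
\end{equation}
Otherwise there would be pairs of norm one whose images tend to zero in $C^\infty$, and by \eqref{eq:global} they would subconverge smoothly to a nonzero element of the kernel.

For $\la>0$ and $\tau\in[0,1]$ consider the equations
\begin{equation}\label{eq:path}
\begin{gathered}
G_\la(F+V)=\tau G_\la(F+\la V_1)+(1-\tau)(G_0(F)-e_n)+\xi,\\
\pr(V-\la V_1,\xi)=0,\qquad \xi\in\Xi,\qquad\|V\|_{C^{10}}\le\delta,
\end{gathered}
\end{equation}
where $\delta\le\delta_1$. For $\tau=1$ and small $\la$ they have the solution $(\la V_1,0)$.

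Every smooth solution is admissible. The $\xi$ are bounded because $\Xi$ is finite dimensional, so by Proposition \ref{prop:estimates} all the solutions lie in one bounded subset of $C^\infty$. Taylor's formula, \eqref{eq:inj} and interpolation give
\[
\|V\|+\|\xi\|\le C\big(\la+\|e_n\|_{H^k}+\|V\|^2_{C^{k+1}}\big)\le C\big(\la+\|e_n\|_{H^k}+\|V\|^{3/2}\big).
\]
Fix $\delta$ so small that the last term can be absorbed. Another interpolation gives \eqref{eq:size}. In particular $\|V\|_{C^{10}}<\delta/2$ when $\la$ is small and $n$ is large.

We claim that, for small $\la>0$ and large $n$, the operator $\mca_{\la,V}$ is surjective between H\"older spaces at every solution. If not, ellipticity gives a sequence of solutions with $\la\to0$ and $n\to\infty$, and smooth pairs $(\phi,\gamma)$ of norm one, with $\gamma\in K$, orthogonal to the range. Then $L_{\la,V}^*\phi$ is bounded in $C^\infty$. By \eqref{eq:global} a subsequence converges smoothly to a pair $(\phi,\gamma)$ of norm one orthogonal to the range of $\mca_{0,0}$. Since $\mca_{0,0}\gamma=(0,\gamma)$, we have $\gamma=0$. Then $\phi$ lies in $\ker L_0^*$ and is orthogonal to $\Xi$, so $\phi=0$. This is a contradiction.

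The set of $\tau$ for which \eqref{eq:path} has a smooth solution is therefore open, by the implicit function theorem and elliptic regularity. It is closed by the $C^\infty$ bounds. So it contains $\tau=0$, which proves the proposition for $\la>0$. For $\la=0$, fix $n$ and take a smoothly convergent subsequence as $\la\to0$.
\end{proof}

\begin{rem}\label{rem:linear}
Take $\la=0$, and let $v:X\to P^\perp$ be any smooth map that vanishes on $U$. Since the equation is linear outside $U$,
\[
G_0(F+v+V)=G_0(F)+Dv-e_n+\xi .
\]
For large $n$ the map $F+v+V$ is again well ramified, by \eqref{eq:box}, and its $\T$-component differs from $\pi$ only in $U$. No bound on $v$ is required.
\end{rem}

\section{Exponential solutions}\label{sec:waves}

Over a ball that contains no branch values, a $Q$-sheeted solution is a $Q$-tuple of maps to $P^\perp=\C^2$. It is injective when it takes values in the configuration space
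\[
\mcc=\{c\in(\C^2)^Q:\sep(c)>0\},\qquad\sep(c)=\min_{j\ne l}|c_j-c_l| .
\]
We assume that $Q\ge2$. The aim of this section is to separate the sheets on a half-space without creating intersections along its boundary.

\begin{lem}\label{lem:curves}
Let $K$ be compact and let $u:K\to\mcc$ be continuous and null-homotopic. Then there is a map
\[
\Gamma:K\times\C\to\mcc,\qquad\Gamma(y,\zeta)=u(y)+\sum_{m=1}^d\gamma_m(y)\zeta^m,
\]
with continuous coefficients, such that $d\ge1$ and $\gamma_d$ is a constant element of $\mcc$.
\end{lem}

\begin{proof}
Choose $r=\binom Q2+2$ pairwise independent linear forms $\ell_\nu$ on $\C^2$, and let $\epsilon_\nu$ span $\ker\ell_\nu$. For polynomials $p_\nu$ of degree less than $Q$, consider the shears
\[
S_\nu(b)=b+p_\nu(\ell_\nu b)\,\epsilon_\nu .
\]
They are bijections of $\C^2$, so they act on $\mcc$. For any $c\in\mcc$, at least two of the $\ell_\nu$ separate the points of $c$. By Lagrange interpolation, $(p_1,\dots,p_r)\mapsto S_r\cdots S_1(c)$ is a submersion at zero. Hence, for $c$ in a compact set and $c'$ close enough to $c$, we can solve $S_r\cdots S_1(c)=c'$ with the $p_\nu$ depending continuously on $(c,c')$.

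Choose $c^0\in\mcc$ whose points are separated by $\ell_r$, and subdivide a homotopy from $c^0$ to $u$ into small steps. This gives $u(y)=g_y(c^0)$, where $g_y$ is a composition of a fixed number of shears. They depend continuously on $y$, and their directions run cyclically through $\epsilon_1,\dots,\epsilon_r$. If one of them acts on the intermediate configuration $c$, add $\prod_j(t-\ell_\nu c_j)$ to its polynomial $p_\nu(t)$. This does not change $g_y(c^0)$, and it makes every polynomial monic of degree $Q$. Put
\[
\Gamma_j(y,\zeta)=g_y(c_j^0+j\zeta\epsilon_r),\qquad j=1,\dots,Q .
\]
These points are distinct for every $\zeta$. A monic shear in the direction $\epsilon_\nu$ changes a leading term $a\zeta^m\epsilon_{\nu'}$, with $\nu'\neq\nu$, into $(a\,\ell_\nu\epsilon_{\nu'})^Q\zeta^{mQ}\epsilon_\nu$. So the leading term of $\Gamma_j$ is $a\,j^d\zeta^d\epsilon_r$ for a constant $a\ne0$.
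\end{proof}

\begin{lem}\label{lem:waves}
Let $K\subset P$ be compact. Let $u$ be a continuous map from a neighborhood of $K$ to $(\C^2)^Q$ that takes values in $\mcc$ on $K\cap\{\Re z\le0\}$. Then there are $Q$-tuples $v_N$ of solutions of $Dv=0$ on $P$, and a constant $c>0$, such that
\begin{itemize}
\item $v_N\to0$ smoothly on compact subsets of $\{\Re z<0\}$ as $N\to\infty$;
\item $\sep(u+v_N)\ge c$ on $K$ for all large $N$.
\end{itemize}
\end{lem}

\begin{proof}
If $h$ is a complex harmonic function, then $(h_z,\ol{h_{\bar x}})$ and $(-\ol{h_{\bar x}},h_z)$ lie in $\ker D$. For a polynomial $a(x,\bar x,z)$, the finite sum
\[
h=\frac{e^{Nz}}N\sum_{j\ge0}\frac{(-\bar z)^j}{j!}(N+\partial_z)^{-j}(\partial_x\partial_{\bar x})^ja
\]
is harmonic, where $N+\partial_z$ is inverted on polynomials. So for every $\C^2$-valued polynomial $\gamma(x,\bar x,z)$ there is a solution equal to $e^{Nz}\gamma+O(|e^{Nz}|/N)$ on compact sets. It tends to zero with all derivatives where $\Re z<0$.

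Let $K_0=K\cap\{\Re z=0\}$. The map $u$ sends an open neighborhood of $K_0$ in this hyperplane into $\mcc$. An open subset of $\R^3$ has the homotopy type of a $2$-complex, and $\mcc$ is $2$-connected because it is the complement of subspaces of codimension four. So $u|_{K_0}$ is null-homotopic and Lemma \ref{lem:curves} applies. By compactness,
\[
\sep\Gamma\ge3c(1+|\zeta|^d)\quad\text{on }K_0\times\C
\]
for some $c>0$. Use the Weierstrass theorem on $K_0$ to replace $\gamma_1,\dots,\gamma_{d-1}$ by nearby polynomials in $x,\bar x,z$. For some $\theta>0$ we then have
\[
\sep\Big(u+\sum\gamma_m\zeta^m\Big)\ge2c(1+|\zeta|^d)\quad\text{on }\big(K\cap\{|\Re z|\le\theta\}\big)\times\C .
\]

Now put $\zeta=e^{Nz}$. The first paragraph, with frequencies $N,2N,\dots,dN$, gives solutions
\[
v_N=\sum\gamma_m\zeta^m+O\big((|\zeta|+|\zeta|^d)/N\big).
\]
For large $N$ they satisfy $\sep(u+v_N)\ge c$ on the part of $K$ where $|\Re z|\le\theta$. Where $\Re z\ge\theta$ the term $\gamma_d\zeta^d$ dominates. Where $\Re z\le-\theta$ we have $v_N\to0$, and $\sep u$ has a positive lower bound. Decrease $c$ if necessary.
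\end{proof}

\section{The existence of embedded desingularizations}\label{sec:main}

\begin{defn}
Let $W$ be a compact connected oriented $4$-manifold. A smooth map $\pi:W\to B^4$ with $\pi^{-1}(\s3)=\partial W$ is a \emph{simple covering} if near each point it is either an orientation preserving diffeomorphism or, in oriented coordinates, the map $(t,\zeta)\mapsto(t,\zeta^2)$. Here $\zeta\in\C$, and $t$ ranges over a plane, or over a half-plane at the boundary.
\end{defn}

\begin{thm}\label{thm:main}
Let $W$ be a compact connected oriented smooth $4$-manifold with nonempty boundary.
\begin{itemize}
\item If $\partial W$ is connected, then $W$ desingularizes $4P$. If $\partial W$ has $k$ components, then $W$ desingularizes $4kP$.
\item More generally, if $W$ is a simple covering of $B^4$ of degree $Q$, then $W$ desingularizes $QP$.
\end{itemize}
\end{thm}

\begin{rem}
A connected oriented $4$-manifold built from handles of index at most two is a simple covering of $B^4$ of degree three \cite{mont4}. So every finitely presented fundamental group, and every closed connected oriented boundary $3$-manifold, already occurs for $3P$. The theorem prescribes the smooth structure, so every exotic copy of $W$ occurs along with $W$.
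\end{rem}

The first statement follows from the second. Piergallini and Zuddas \cite{pz} prove that $W$ is a simple four-fold branched cover of $\s4$ with $k$ open balls removed, branched over a properly and self-transversely immersed locally flat surface. As they note, this holds in the smooth as well as the PL category. The case $k=1$ is immediate. In general the base is itself a simple $k$-fold covering of $B^4$, branched over $k-1$ small unknotted $2$-spheres with monodromies $(j,j+1)$. The ramification spheres bound disjoint $3$-discs, so the branch surface of the first covering can be isotoped off them. The composition is then a simple covering of degree $4k$.

For the second statement we may assume that $Q\ge2$. Make the covering a product near the boundary and double it to a covering of $\s4=P\cup\{\infty\}$. We may assume that the branch values and $B^4$ lie in the interior of a large closed ball $B'\subset P$. The covering is trivial outside $B'$. Place $B'$ in a large flat torus $\T$ and extend trivially over $T_0=\T\setminus B'$. This gives a closed connected $X$ and a map
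\[
\pi_0:X\to\T,\qquad \pi_0^{-1}(B^4)\cong W,
\]
transverse to $\s3$. Near its critical surface, $\pi_0$ is the fiberwise squaring map of a disc bundle followed by an immersion. By a small perturbation we make the branch surface analytic and self-transverse. By uniqueness of tubular neighborhoods we may then assume \eqref{eq:normal}.

Put $X_0=\pi_0^{-1}(T_0)$ and $X_1=\pi_0^{-1}(B')$. Call $F=(\pi,u)$ a \emph{solution} if it is well ramified, $F^*\psi^0=0$ on $X_1$, $\pi=\pi_0$ near $\ol X_0$, and $\pi^{-1}(B')=X_1$. Let
\[
Z(F)=\{b\in B': F\text{ is not injective on }\pi^{-1}(b)\}.
\]
This set is compact, since $F$ is an immersion. The next two lemmas produce a solution for which it is empty.

\begin{lem}\label{lem:start}
There is a solution $F=(\pi,u)$, with $\pi$ as close to $\pi_0$ in $C^1$ as we wish, such that $Z(F)$ contains no critical value of $\pi$.
\end{lem}

\begin{proof}
Let $R$ be the critical surface of $\pi_0$, let $\Sigma=\pi_0(R)$, and let $S=\pi_0^{-1}(\Sigma)$. Let $R^+$ be the union of $R$ and the finitely many points over the double points of $\Sigma$. Then $S\setminus R^+$ is a smooth surface. Take $u$ from Lemma \ref{lem:local}, and make it locally constant near $R^+\setminus R$. We can choose $b_0$ and these constants so that $F=(\pi_0,u)$ is injective on $R^+$, and hence on the closure of a neighborhood $U_1$ of $R^+$.

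The pairs $y\ne y'$ in $S$ with $\pi_0(y)=\pi_0(y')$ and $y\notin U_1$ form a compact set covered by finitely many surfaces. The condition $u(y)=u(y')$ has codimension four. So after a small generic change of $u$, supported away from $R^+$, the map $F$ is injective on $S$.

Next we make $Du$ vanish to infinite order on $S$. Use a partition of unity to divide $Du$ near $S$ into pieces supported in small charts away from $R^+$. In each chart $S$ lies in a hypersurface, which is noncharacteristic because $D$ is elliptic. Solve the formal Cauchy problem for that piece with zero initial data, and apply Borel's lemma. Subtracting these corrections does not change $u$ on $S$ or near $R^+$.

Let $S_r$ be the preimage of the closed $r$-neighborhood of $\Sigma$. For some $r_0>0$, the immersion $F$ is injective on $S_{r_0}$. Fix a thin tubular neighborhood $U$ of $R$. Cutting off at distance comparable to $r$, write $Du=e_r+f_r$. Here $e_r=O(r^m)$ in $C^j$ for all $m$ and $j$, and $f_r$ has compact support in
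\[
Y_r=X\setminus(\ol U\cup S_r).
\]
For small $r$ the set $Y_r$ is connected, being the complement of a regular neighborhood of a $2$-complex. Lemma \ref{lem:runge} gives $v_r$ supported in $Y_r$ such that $D(u+v_r)=e_r'+g_r$, where $g_r$ is supported in $X_0$, and $e_r'$ vanishes on $U$ and obeys the same bounds as $e_r$.

Let $r\to0$ along a sequence. Proposition \ref{prop:deform} and Remark \ref{rem:linear} give solutions $F+v_r+V_r$ with $\|V_r\|_{C^2}=O(r^2)$. By \eqref{eq:box} the critical surface has moved by $O(r^2)$, so all points over the new critical values lie in $S_r$. There the solution equals $F+V_r$, which is injective on $S_{r_0}$ for small $r$.
\end{proof}

\begin{lem}\label{lem:sweep}
Let $F=(\pi,u)$ be a solution. Let $T\supset T_0$ be a connected open set and $A\subset\T$ a small open ball, such that $\ol T\cup\ol A$ contains no critical value of $\pi$ and $\partial A\cap T\ne\varnothing$. If $Z(F)\subset T\cup A$, then there is a solution $F'=(\pi',u')$ with $Z(F')\subset T$. The map $\pi'$ can be taken arbitrarily close to $\pi$ in $C^1$, and equal to it outside any given neighborhood of the critical surface.
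\end{lem}

\begin{proof}
Let $A'$ be a slightly larger ball. Choose the neighborhood $U$ so small that $\pi(\ol U)$ misses $\ol T\cup\ol{A'}$. Over $\ol{A'}$ the map $u$ is a $Q$-tuple. Let $K=(B'\cap\ol{A'})\setminus T$. By hypothesis, $u$ takes values in $\mcc$ on $K\setminus A$.

Choose $b\in\partial A\cap T$, and an orientation preserving M\"obius transformation that sends $b$ to $\infty$ and $A$ to $\{\Re z>0\}$. It sends $K$ to a compact set. The Fueter equation is conformally covariant (Appendix \ref{app:algebra}), and the transformation acts on every sheet by the same invertible matrix. So Lemma \ref{lem:waves} gives $Q$-tuples $v_N$ in $\ker D$ on $\ol{A'}\setminus\{b\}$ that tend to zero smoothly on compact sets disjoint from $\ol A$. They satisfy $\sep(u+v_N)\ge c$ on $K$, where $c>0$ does not depend on $N$.

Cut off $v_N$ in $A'\setminus\ol A$, and also in a small ball about $b$ contained in $T$. Regard the result as a map $X\to P^\perp$. For large $N$ the separation on $K$ still has a positive lower bound independent of $N$. The error in the equation caused by the first cutoff tends to zero in $C^\infty$. The error caused by the second has compact support in $\pi^{-1}(T)$. Every component of $\pi^{-1}(T)$ covers $T$, and hence meets $X_0$, so Lemma \ref{lem:runge} applies to this second error.

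We obtain maps $\tilde v_N$ with the following properties. They vanish outside $\pi^{-1}(T\cup A')$. On $X_1$ we have $D\tilde v_N=e_N$, where $e_N\to0$ in $C^\infty(X)$ and $e_N=0$ on $U$. Finally, $\sep(u+\tilde v_N)$ is bounded below on $K$ independently of $N$.

Proposition \ref{prop:deform} and Remark \ref{rem:linear} give solutions $F'=F+\tilde v_N+V_N$ with $V_N\to0$ smoothly. For large $N$, $F'$ is injective over $K$. Over the compact set $B'\setminus(T\cup A')$ it equals $F+V_N$. This is a $C^1$-small perturbation of an injective immersion, so it is injective there as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start with the solution of Lemma \ref{lem:start}, and let $\Sigma$ be its surface of critical values. Consider chains of small balls $A_1,\dots,A_m$, with closures in $\T\setminus\Sigma$, such that $\partial A_j$ meets
\[
T_{j-1}=T_0\cup A_1\cup\dots\cup A_{j-1}.
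\]
The set of points that lie in $T_m$ for some chain is open and closed in the connected manifold $\T\setminus\Sigma$. Chains can be concatenated, so by compactness there is one with $Z(F)\subset T_m$. Each $T_j$ is connected. Apply Lemma \ref{lem:sweep} to $A_m,A_{m-1},\dots,A_1$ in turn, keeping the critical values outside $\ol T_m$. The result is a solution $F=(\pi,u)$ with $Z(F)\subset T_0\cap B'=\varnothing$. Thus $F$ embeds $X_1$, and $\pi$ is as close to $\pi_0$ in $C^1$ as we wish.

Now apply Proposition \ref{prop:deform} to this $F$, with $e_n=0$ and $\la>0$. We obtain maps $(\pi_\la,u_\la)$ that converge smoothly to $F$ and annihilate $\psi^\la$ on $X_1$. For small $\la$,
\[
(\pi_\la,\sqrt\la\,u_\la):X_1\to B'\times P^\perp\subset\Oc
\]
is therefore a Cayley embedding. Let $M_\la$ be the part of its image in $B^8$. The function $|\pi_\la|^2+\la|u_\la|^2$ is close in $C^1$ to $|\pi_0|^2$, which has $1$ as a regular value. So $M_\la$ meets $\s7$ transversely and is diffeomorphic to $W$. As $\la\to0$ the embeddings converge smoothly to $(\pi,0)$, and $\pi$ has degree $Q$. Hence $M_\la$ converges to $Q[B^4]$ as a current and to $B^4$ in Hausdorff distance.
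\end{proof}

\section{Associative $3$-folds}\label{sec:assoc}

Split $\Oc=\R\oplus\R^7$ and $P=\R\oplus P_0$, where the first factor is the $\Im x$-axis. A $3$-fold $M\subset\R^7$ is associative exactly when $\R\times M$ is Cayley \cite{hl}. Define desingularizations of $QP_0$ in the unit ball of $\R^7$ as before.

\begin{thm}\label{thm:assoc}
Every closed connected oriented $3$-manifold $Y$, with three disjoint open balls removed, is an embedded associative desingularization of $3P_0$.
\end{thm}

\begin{proof}
By the theorem of Hilden and Montesinos \cite{hilden,mont3}, $Y$ is a simple three-fold cover of $\s3$ branched over a link. Put the link in the interior of the unit ball of $P_0$. The preimage of this ball is $Y$ with three balls removed. Extend the covering trivially over a flat $3$-torus, and take the product with a circle in the $\Im x$ direction.

We repeat the proof of Theorem \ref{thm:main} with all data invariant under this circle. In Lemma \ref{lem:local}, invariant data give an invariant solution by uniqueness. In Lemma \ref{lem:runge} we average over the circle. In Proposition \ref{prop:deform} we choose $\mathcal N$, $\mathcal K$ and $V_1$ invariantly and work in the spaces of invariant sections, to which the estimates of Section \ref{sec:estimates} apply. The choices in Lemma \ref{lem:start} are made on the three dimensional quotient.

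In Lemma \ref{lem:waves} we take $K\subset P_0$ and use polynomials in $\Re x$ and $z$. The resulting solutions do not depend on $\Im x$. In Lemma \ref{lem:sweep} we use balls and M\"obius transformations of $P_0$. This is possible because, on invariant maps, $D$ is the Dirac operator of $\R^3$, which is also conformally covariant. The Cayley embeddings obtained are products of the circle with associative embeddings, and we intersect the latter with the unit ball of $\R^7$.
\end{proof}

\appendix

\section{$\Spin(7)$ algebra}\label{app:algebra}

A $4$-plane is Cayley, up to orientation, exactly when the imaginary part of the quadruple cross product vanishes on it \cite{hl}. The seven components span the seven dimensional irreducible summand of $\Lambda^4\Oc^*$, which is $\mathfrak{so}(8)\cdot\Phi$. Write $(z_1,z_2,z_3,z_4)=(x,z,w,s)$ and $\om=\om^1$. Along the infinitesimal rotation $\dot z_1=c\bar z_2$, $\dot z_2=-c\bar z_1$ we have
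\[
\dot\om=i\bar c\,\ed z_1\w\ed z_2-ic\,\ed\bar z_1\w\ed\bar z_2,\qquad\dot\Omega=2ic\,\om\w\ed z_3\w\ed z_4,
\]
and hence
\[
\dot\Phi=2\Re\big(i\bar c\,\om\w(\ed z_1\w\ed z_2-\ed\bar z_3\w\ed\bar z_4)\big).
\]
Even permutations of the coordinates give $\psi_1,\psi_2,\psi_3$ for $\la=1$, and the scalar rotation gives $\psi_4$.

The identity
\[
(\partial_{\bar z}+j\partial_{\bar x})(w-j\bar s)=(w_{\bar z}+\bar s_x)+j(w_{\bar x}-\bar s_z)
\]
identifies $\ker D$ with the Fueter regular functions of the quaternion $y=z+jx$. If $f$ is regular, so is $|y|^{-2}y^{-1}f(y^{-1})$ \cite{sud}. More generally, for each orientation preserving M\"obius transformation $m$ there is a smooth invertible matrix function $M$, defined where $m$ is finite, such that $u\mapsto M\cdot(u\circ m)$ preserves $\ker D$. This is the conformal covariance of the Dirac operator, which holds in every dimension \cite{hitchin}.

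\section{A Goursat problem}\label{app:goursat}

We solve \eqref{eq:goursat} near $t=0$. Write $u=b_0+b_1\zeta+\tilde u$. Then
\[
\tilde u_{\bar\zeta}=\bar\zeta(\mathcal P\tilde u+f)
\]
with $f$ analytic, and $\tilde u$ is required to have no terms free of $\bar\zeta$. The operator $\mathcal P$ does not lower the degree in $(\zeta,\bar\zeta)$. So this equation and its conjugate determine the homogeneous parts of $\tilde u$ and $\ol{\tilde u}$ recursively.

Treat $\zeta$ and $\bar\zeta$ as independent variables and put $r=\zeta+\bar\zeta$. For large $C$ and small $\varrho$, consider
\[
\Upsilon_r=\frac{Cr}{1-(r+t_1+t_2)/\varrho}\,(1+\Upsilon+\Upsilon_r+\Upsilon_{t_1}+\Upsilon_{t_2}),\qquad\Upsilon(0,t)=0 .
\]
The equation can be solved for $\Upsilon_r$ near $r=0$. By the Cauchy--Kovalevskaya theorem it has a convergent solution, whose coefficients are nonnegative. Both $\partial_\zeta$ and $\partial_{\bar\zeta}$ act on $\Upsilon(\zeta+\bar\zeta,t)$ as $\partial_r$. By induction on the degree, this series majorizes every component of $\tilde u$ and $\ol{\tilde u}$. So the formal solution converges.

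\end{document}
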